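# Sharp boundary corrections for eigenvalue means of biharmonic and polyharmonic operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constants, the deficit in the Berezin–Li–Yau and Levine–Protter inequalities, for every open set of finite measure and every energy. This gives a universal correction of the optimal relative order $k^{-1/d}$. We then find the sharp constant in the two-term bound of Buoso, Provenzano and Stubbe, by proving two-term asymptotics for Riesz means of every positive order on rough sets. For clamped plates in dimensions 2 and 3, our geometric hypothesis is also necessary.

## 1. Introduction

Let $d\ge2$, $m\ge1$, and let $\Omega\subset\mathbb R^d$ be open with $0<|\Omega|<\infty$. Let $H$ be the operator $(-\Delta)^m$ defined by the form
$$Q(u)=\int|D^mu|^2=\int|\xi|^{2m}|\hat u|^2\quad\text{on }H^m_0(\Omega).$$
Its eigenvalues are $\Lambda_j$, with real orthonormal eigenfunctions $u_j$. The case $m=2$ is the clamped plate. Put
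$$R_\gamma(z)=\sum_j(z-\Lambda_j)_+^\gamma,\qquad L_{\gamma,d}=(2\pi)^{-d}\int_{\mathbb R^d}(1-|\xi|^{2m})_+^\gamma d\xi,\qquad h=z^{-1/(2m)}.$$
Let $\delta(x)=\operatorname{dist}(x,\Omega^c)$ and $\omega_h=\{x\in\Omega:\delta(x)<h\}$. Let $B_d$ be the volume of the unit ball, $C_d=4\pi^2B_d^{-2/d}$ and $z_k=C_d^m(k/|\Omega|)^{2m/d}$. The *deficit* is
$$D(h)=L_{1,d}|\Omega|-z^{-1-d/(2m)}R_1(z).$$

### Previous results

**Upper bounds on the deficit.** For $m=2$, Buoso, Provenzano and Stubbe [BPS, Theorems 4.1 and 4.5] bound $R_1$ from below in terms of a bounded test function; see [HPS] for $m=1$. If $|\omega_h|/h\to|\partial\Omega|$, they deduce
$$\frac1k\sum_{j\le k}\Lambda_j\le\frac d{d+4}z_k+M_d\frac{|\partial\Omega|}{|\Omega|}z_k^{3/4}+o(k^{3/d}),\tag{1}$$
with a non-sharp constant. For example, $M_2=52/3$.

**Lower bounds on the deficit.** The inequality $D\ge0$, equivalently $\frac1k\sum_{j\le k}\Lambda_j\ge\frac d{d+2m}z_k$, is due to Berezin, Li–Yau and Levine–Protter [Be, LY, LP]. Melas [Me] gained a relative term of order $k^{-2/d}$ that depends on the moment of inertia; see [JL] for recent polyharmonic versions. For $m=1$, corrections of boundary order are known for $\gamma\ge3/2$ [We, GLW] and under geometric assumptions [FL1, FL3]. The best corrections I know that depend only on the volume are also for $m=1$. They are exponentially small for general sets (Frank–Larson–Pfeiffer [FLP]), and of relative order $k^{-2/d}$ for bounded sets (Wang–Xie [WX]).

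**Asymptotics.** Let $m\le2$. On smooth domains satisfying the nonperiodicity and nonblocking conditions, in particular on balls, the counting function satisfies
$$N(z)=L_{0,d}|\Omega|z^{\frac d{2m}}-\frac\kappa4L_{0,d-1}|\partial\Omega|z^{\frac{d-1}{2m}}+o(z^{\frac{d-1}{2m}});\tag{2}$$
see [SV] and [BPS, §3.2]. Here $\kappa=1$ for the Dirichlet Laplacian. For the clamped plate,
$$\kappa=\kappa_d:=1+\frac{\Gamma(\frac{d+1}4)}{\sqrt\pi\,\Gamma(\frac{d+3}4)}.$$
For the Navier, Kuttler–Sigillito and free plates, defined below, $\kappa$ equals $1$, $-1$ and an explicit number $\kappa^F_{d,a}$, respectively.

For the Laplacian, Frank and Larson [FL1, FL2] proved the corresponding expansion of $R_\gamma$, $\gamma>0$, on Lipschitz domains. I know of no such result for $m\ge2$, nor for general rectifiable boundaries when $m=1$.

### New results

Define
$$E(h)=\inf\Big\{\int_\Omega(1-\phi)^2+h^2\|\nabla\phi\|^2+h^{2m}Q(\phi):\ \phi\in H^m_0(\Omega)\text{ real}\Big\}.$$

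**Theorem 1.** There are $c,C>0$, depending only on $d$ and $m$, such that for every $\Omega$ and every $h>0$,
$$cE(h)\le D(h)\le CE(h).$$
Moreover:

(a) $c\sup_{|y|\le h}|\Omega\setminus(\Omega+y)|\le D(h)\le C|\omega_h|$.

(b) If $d<2m$, then $c|\omega_h|\le D(h)\le C|\omega_h|$.

(c) $D(h)\ge c\min\{|\Omega|,h|\Omega|^{1-1/d}\}$, and for every $k\ge1$,
$$\frac1k\sum_{j\le k}\Lambda_j\ge\frac d{d+2m}\,z_k\,\big(1+ck^{-1/d}\big).$$

Thus the best test function captures the true size of the deficit. Part (c) improves the order of the corrections in [FLP, WX], and its order is optimal by Theorem 3.

For $m=2$ and $-\frac1{d-1}<a<1$, put $Q_a(u)=\int_\Omega(1-a)|D^2u|^2+a|\Delta u|^2$. The *free*, *Navier* and *Kuttler–Sigillito* plates are defined by $Q_a$ on the spaces
$$V=H^2(\Omega),\qquad V=H^2(\Omega)\cap H^1_0(\Omega),\qquad V=\{u\in H^2(\Omega):\partial_\nu u=0\}.$$

**Theorem 2.** Suppose the Neumann Laplacian ($m=1$) or the free plate ($m=2$) on $\Omega$ has discrete spectrum $(\mu_j)$. Then, with $c>0$ depending only on $d$ and $a$,
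$$\frac1k\sum_{j\le k}\mu_j\le\frac d{d+2m}\,z_k\,\big(1-ck^{-1/d}\big)\qquad(k\ge1).$$

This sharpens the Kröger–Laptev inequality [Kr, La]. For $m=1$, compare [HS], where the correction depends on the width, and [FLP], where it is exponentially small.

Next, let $Z$ be the set of points of $\partial\Omega$ at which $\Omega$ has Lebesgue density one. Define the perimeter with cracks counted twice:
$$S(\Omega)=\operatorname{Per}(\Omega)+2\sup\{\mathcal H^{d-1}(A):A\subset Z\text{ Borel and countably }(d-1)\text{-rectifiable}\}.$$
Consider the condition
$$\lim_{h\to0}|\omega_h|/h=S(\Omega)<\infty.\tag{M}$$
By (11) below, (M) follows from the hypothesis of (1) when $|\partial\Omega|$ is read as the perimeter. It also holds whenever $\partial\Omega$ is contained in finitely many Lipschitz images of compact subsets of $\mathbb R^{d-1}$ [Vi]. This includes bounded Lipschitz domains, and all bounded planar domains whose boundary has finite length and finitely many components.

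**Theorem 3.** There is a constant $\kappa=\kappa(d,m)$, equal to $1$ for $m=1$ and to $\kappa_d$ for $m=2$, with the following properties.

(i) If (M) holds, then for every $\gamma>0$, as $z\to\infty$,
$$R_\gamma(z)=L_{\gamma,d}|\Omega|z^{\gamma+\frac d{2m}}-\frac14L_{\gamma,d-1}\,\kappa S(\Omega)\,z^{\gamma+\frac{d-1}{2m}}+o(z^{\gamma+\frac{d-1}{2m}}).\tag{3}$$
For $m=2$, (1) becomes an equality when $|\partial\Omega|$ is replaced by $S(\Omega)$ and $M_d$ by
$$M_d^*=\frac{2\pi\kappa_dB_{d-1}}{(d+3)B_d}\qquad(M_2^*=1.41\ldots).$$

(ii) Conversely, if $d<2m$, $S(\Omega)<\infty$ and (3) holds for one $\gamma>0$, then (M) holds.

The restriction $d<2m$ in Theorems 1(b) and 3(ii) is necessary. For $d\ge2m$, deleting a relatively closed discrete set changes neither the spectrum nor $S(\Omega)$, but can make $|\omega_h|/h$ unbounded.

Finally, let $\Omega$ be bounded and Lipschitz, and let $V$ be the Navier or Kuttler–Sigillito space. Choose real functions $v_1,v_2,\dots$ with dense span in $V$. For $y\in\partial\Omega$, let $W(y)$ be the span of the traces $\nabla v_i(y)$. Every real $v\in V$ has $\nabla v(y)\in W(y)$ a.e., so $W$ is independent of the choice up to null sets.

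Let $\Gamma_V$ be the set where $W(y)$ is as large as the boundary condition allows: $\mathbb R\nu(y)$ for Navier, and $\nu(y)^\perp$ for Kuttler–Sigillito. It contains almost all of each smooth part of $\partial\Omega$.

**Theorem 4.** Let $\Omega$ be bounded and Lipschitz, $m=2$ and $\gamma>0$. Then (3) holds with $\kappa S(\Omega)$ replaced by

- $\kappa^F_{d,a}|\partial\Omega|$ for the free plate;
- $|\Gamma_V|+\kappa_d|\partial\Omega\setminus\Gamma_V|$ for the Navier plate;
- $-|\Gamma_V|+\kappa_d|\partial\Omega\setminus\Gamma_V|$ for the Kuttler–Sigillito plate, if $d\le3$.

There is a planar $C^{1,1/2}$ domain with $|\Gamma_V|=0$ for both of the last two problems. So their smooth-boundary coefficients can fail on $C^1$ domains, and the Kuttler–Sigillito term can change sign.

## 2. Proofs of Theorems 1 and 2

By scaling we take $h=z=1$ and write $D,E$. The Fourier transform is unitary, and functions on $\Omega$ are extended by zero. Implicit constants in this section do not depend on $\Omega$. Put
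$$\chi=1_\Omega,\qquad e_p=\chi e^{ip\cdot x},\qquad g(y)=|\Omega\setminus(\Omega+y)|=\int(1-\cos q\cdot y)|\hat\chi(q)|^2dq.$$

### The bound $E\lesssim D$

Let $\alpha(\xi)=(|\xi|^{2m}-1)_+$, $\beta(\xi)=(1-|\xi|^{2m})_+$, and
$$\Pi(\xi,p)=\sum_{\Lambda_j<1}\hat u_j(\xi)\overline{\hat u_j(p)},\qquad\Pi'(\xi,p)=\sum_{\Lambda_j\ge1}\hat u_j(\xi)\overline{\hat u_j(p)}.$$
Parseval's identity in $L^2(\Omega)$ gives
$$\Pi(\xi,p)+\Pi'(\xi,p)=(2\pi)^{-d/2}\hat\chi(\xi-p).\tag{4}$$
We have $L_{1,d}|\Omega|=\sum_j\int\beta|\hat u_j|^2$ and $R_1(1)=\sum_{\Lambda_j<1}\int(\beta-\alpha)|\hat u_j|^2$. Subtracting, and using orthonormality of the $\hat u_j$,
$$D=\iint\Big(\alpha(\xi)|\Pi(\xi,p)|^2+\beta(p)|\Pi'(\xi,p)|^2\Big)d\xi\,dp.\tag{5}$$
These are the two usual remainders in Berezin's argument (cf. [FLP]). The point is that (4) prevents both from being small. Indeed,
$$D\gtrsim\int|\hat\chi(q)|^2\int\min\{\alpha(p+q),\beta(p)\}\,dp\,dq.$$
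For $q\neq0$ and $t=\min\{|q|,1\}$, the set
$$Y_q=\{p:\ p\cdot q\ge|p||q|/2,\ \ 1-t/8\le|p|\le1-t/16\}$$
has measure $\gtrsim t$. On it $|p+q|\ge1+3t/8$, so the minimum above is at least $t/16$. Hence
$$\int\min\{|q|^2,1\}|\hat\chi(q)|^2dq\lesssim D.\tag{6}$$

Now let $B=\{|p|<1/2\}$ and define $\phi$ by
$$\hat\phi(q)=\frac{(2\pi)^{d/2}}{|B|}\int_B\Pi(p+q,p)\,dp.$$
Then $\phi$ is a constant multiple of $\sum_{\Lambda_j<1}u_j(x)\int_Be^{-ip\cdot x}\overline{\hat u_j(p)}\,dp$. The last factors are real, and all their derivatives are bounded. So $\phi$ is real and belongs to $H^m_0(\Omega)$.

By (4), $\hat\chi-\hat\phi$ is the same average of $\Pi'$. On $B$ we have $\beta\ge3/4$, and also $\alpha(p+q)\gtrsim|q|^{2m}$ when $|q|>2$. So Cauchy–Schwarz and (5) give
$$\|\chi-\phi\|^2\lesssim D,\qquad\int_{|q|>2}|q|^{2m}|\hat\phi|^2\lesssim D.$$
The first of these bounds and (6) give $\int_{|q|\le2}|q|^2|\hat\phi|^2\lesssim D$. Therefore $E\lesssim D$.

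### The bound $D\lesssim E$

Take a real $\phi\in H^m_0(\Omega)$ and put $\mathcal E=\|\chi-\phi\|^2+\|\nabla\phi\|^2+Q(\phi)$. Fix $|p|<1$ and set
$$\lambda=|p|^{2m},\quad s_0=(1+\lambda)^{-1},\quad A=(H+1)^{-1},\quad f=\phi e^{ip\cdot x}.$$
Write $\langle v,w\rangle_*=Q(v,w)+\langle v,w\rangle$. Since
$$\big||p+q|^{2m}-\lambda\big|\lesssim(1+|p+q|^{2m})^{1/2}(|q|+|q|^m),$$
we have $|Q(v,f)-\lambda\langle v,f\rangle|\lesssim\|v\|_*\mathcal E^{1/2}$ for $v\in H^m_0(\Omega)$. The identity
$$\langle v,Ae_p-s_0f\rangle_*=\langle v,e_p-f\rangle-s_0\big(Q(v,f)-\lambda\langle v,f\rangle\big)$$
then gives $\|Ae_p-s_0f\|^2\lesssim\mathcal E$. Hence $\|(A-s_0)e_p\|^2\lesssim\mathcal E$.

Next,
$$\langle e_p,Ae_p\rangle\ge2\operatorname{Re}\langle e_p,s_0f\rangle-\|s_0f\|_*^2
=s_0|\Omega|-s_0\|\chi-\phi\|^2-s_0^2\int(|p+q|^{2m}-\lambda)|\hat\phi(q)|^2dq.$$
Since $|\hat\phi|^2$ is even, the term linear in $q$ integrates to zero. So $\langle e_p,(A-s_0)e_p\rangle\ge-C\mathcal E$.

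For $0<s\le1$,
$$(2-1/s)_+\ge1-\lambda+s_0^{-2}(s-s_0)-16(s-s_0)^2.$$
For $s\ge1/4$ this holds because the Taylor remainder of $2-1/s$ at $s_0$ is $-(s-s_0)^2/(ss_0^2)$. For $s<1/4$ the right side is negative.

The spectral theorem for $A$ now yields $\langle e_p,(1-H)_+e_p\rangle\ge(1-\lambda)|\Omega|-C\mathcal E$. Thus
$$R_1(1)\ge(2\pi)^{-d}\int_{|p|<1}\langle e_p,(1-H)_+e_p\rangle\,dp\ge L_{1,d}|\Omega|-C\mathcal E.$$

### Parts (a)–(c)

(a) The lower bound follows from (6) and the formula for $g$. For the upper bound, as in [BPS], let $\phi$ be a mollification of $1_{\{\delta\ge1/2\}}$ at scale $1/4$. This gives $E\lesssim|\omega_1|$.

(b) Let $(x_i)$ be a maximal $1$-separated subset of $\Omega^c$. The balls $O_i=B(x_i,2)$ cover $\omega_1$ with bounded overlap. If $d<2m$, every $\phi\in H^m_0(\Omega)$ is continuous on $\mathbb R^d$ and vanishes at $x_i$. So $\sup_{O_i}|\phi|\lesssim\|\nabla\phi\|_{H^{m-1}(O_i)}$, and
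$$|\Omega\cap O_i|\le2\int_{\Omega\cap O_i}(1-\phi)^2+C\|\nabla\phi\|^2_{H^{m-1}(O_i)}.$$
Summing over $i$ gives $|\omega_1|\lesssim E$.

(c) Since $\int|\Omega\cap(\Omega+y)|\,dy=|\Omega|^2$, the centred ball of volume $2|\Omega|$ contains a point $y$ with $g(y)\ge|\Omega|/2$. The function $g$ is subadditive. Splitting $y$ into $\lceil|y|\rceil$ equal steps gives
$$\sup_{|y|\le1}g(y)\gtrsim\min\{|\Omega|,|\Omega|^{1-1/d}\}.\tag{7}$$
With (a), this proves the first claim. For the second, undo the scaling and use
$$\sum_{j\le k}\Lambda_j=\max_z\big(kz-R_1(z)\big)\ge\frac d{d+2m}kz_k+kz_k\frac{D(z_k^{-1/(2m)})}{L_{0,d}|\Omega|}.\qquad\blacksquare$$

### Proof of Theorem 2

Let $w_j$ be the orthonormal eigenfunctions. Put $b(\xi,p)=\xi\cdot p$ if $m=1$, and $b(\xi,p)=(1-a)(\xi\cdot p)^2+a|\xi|^2|p|^2$ if $m=2$. The $e_p$ lie in the form domain, so
$$\sum_j(\mu_j-1)\hat w_j(\xi)\overline{\hat w_j(p)}=(2\pi)^{-d/2}\big(b(\xi,p)-1\big)\hat\chi(\xi-p).\tag{8}$$
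Integrating the diagonal over the unit ball gives
$$D':=\sum_j(1-\mu_j)_+-L_{1,d}|\Omega|=\sum_j(1-\mu_j)_+\int_{|\xi|>1}|\hat w_j|^2+\sum_j(\mu_j-1)_+\int_{|p|<1}|\hat w_j|^2.$$

Let $a_j=|\mu_j-1|^{1/2}(1+|\xi|^{2m})^{-1/2}\hat w_j$. The energy density is nonnegative, so for $u\in H^m(\mathbb R^d)$,
$$\sum_j|\mu_j-1||\langle w_j,u\rangle|^2\le\int(1+|\xi|^{2m})|\hat u|^2.$$
By duality, $\|\sum c_ja_j\|^2\le\sum|c_j|^2$.

Divide (8) by $(1+|\xi|^{2m})^{1/2}(1+|p|^{2m})^{1/2}$ and take the $L^2$ norm over $|p|<1<|\xi|$. Use the last inequality in $p$ for the terms with $\mu_j<1$, and in $\xi$ for the others. We get
$$\int J(q)|\hat\chi(q)|^2dq\lesssim D',\qquad J(q)=\int_{|p|<1<|p+q|}\frac{|b(p+q,p)-1|^2}{1+|p+q|^{2m}}\,dp.$$
The radial function $J$ is continuous and positive for $q\ne0$, and it has a positive limit at infinity. For small $q$ and $p\in Y_q$,
$$b(p+q,p)=|p|^m|p+q|^m+O(|q|^2)\ge1+|q|/10.$$
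Thus $J(q)\gtrsim\min\{|q|^3,1\}$.

Because $\chi$ takes only the values $0$ and $1$,
$$|\chi(x+y)-\chi(x-y)|\le|\chi(x+y)-2\chi(x)+\chi(x-y)|.$$
By Plancherel, $g(2y)\lesssim\int\min\{|q|^4,1\}|\hat\chi|^2\lesssim D'$ for $|y|\le1$. Now (7) and scaling give
$$\sum_j(z-\mu_j)_+\ge L_{1,d}|\Omega|z^{1+\frac d{2m}}\big(1+c\min\{1,h|\Omega|^{-1/d}\}\big).$$
Hence in $\sum_{j\le k}\mu_j=\max_z(kz-\sum_j(z-\mu_j)_+)$ only $z\le Cz_k$ matter. For those $z$ the last factor is at least $1+c'k^{-1/d}$. So the maximum is at most $\frac d{d+2m}kz_k(1+c'k^{-1/d})^{-2m/d}$. ∎

## 3. The spectral function

Fix $\gamma>0$ and an integer $N$ with $2mN>d/2+1$. Let $U$ be open, and let $A$ be any nonnegative self-adjoint extension of $(-\Delta)^m|_{C_c^\infty(U)}$ in $L^2(U)$. Interior regularity gives
$$\|u\|_{C^1(B(x,s/2))}\le C_s\|(A+1)^Nu\|\qquad\text{if }B(x,s)\subset U.\tag{9}$$
Let $e_A(x)$ be the squared norm of the functional $\psi\mapsto((1-A)_+^{\gamma/2}\psi)(x)$. This is the diagonal of the kernel of $(1-A)_+^\gamma$.

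The next lemma extends [FL2, Theorem 2.1] to higher order. We use a contour argument in the manner of Pleijel [Pl].

**Lemma 5.** If $B(x,R)\subset U$ and $R\ge1$, then $|e_A(x)-L_{\gamma,d}|\le C_{d,m,\gamma}R^{-1-\gamma}$.

*Proof.* Take $x=0$, and fix an integer $M>1+\gamma$. By (9) there is $k\in L^2(U)$ with $u(0)=\langle k,(A+1)^Nu\rangle$. Let $\mu$ be the spectral measure of $A$ at $k$, and put $\tau(\zeta)=\int(\lambda-\zeta)^{-1}d\mu(\lambda)$. Define $k_0,\mu_0,\tau_0$ in the same way for $A_0=(-\Delta)^m$ on $\mathbb R^d$. Thus $\hat k_0=(2\pi)^{-d/2}(1+|\xi|^{2m})^{-N}$.

Write $\zeta=e^{i\theta}$ with $0<|\theta|\le\pi$, so that $\operatorname{dist}(\zeta,[0,\infty))\asymp|\theta|$. Cauchy's formula and Fubini's theorem, which applies since $\gamma>0$, give
$$e_A(0)-L_{\gamma,d}=-\frac1{2\pi i}\oint_{|\zeta|=1}(1-\zeta)^\gamma(1+\zeta)^{2N}\big(\tau(\zeta)-\tau_0(\zeta)\big)d\zeta.$$
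It therefore suffices to prove
$$|\tau(\zeta)-\tau_0(\zeta)|\lesssim\begin{cases}(R|\theta|)^{-M},&|\theta|\ge1/R,\\(R|\theta|)^{-1},&|\theta|\le1/R.\end{cases}\tag{10}$$

Choose a real $\eta\in C_c^\infty(B(0,R))$, equal to $1$ on $B(0,R/2)$, with $|\partial^\alpha\eta|\lesssim R^{-|\alpha|}$. Away from the origin $k_0$ is smooth, with rapidly decaying derivatives. Hence
$$\eta k_0-k=(A+1)^{-N}[(A_0+1)^N,\eta]k_0=O(R^{-M})\quad\text{in }L^2.$$
Let $v_\zeta=(A_0-\zeta)^{-1}k_0$ and $r_\zeta=[A_0,\eta]v_\zeta$. For $|\alpha|\le2m$, the derivatives of order $M$ of $\xi^\alpha\hat v_\zeta$ are $O((||\xi|-1|+|\theta|)^{-M-1})$ for $|\xi|\le2$, and $O(|\xi|^{-2mN})$ otherwise. By Plancherel,
$$\|v_\zeta\|_{H^{2m}(|x|>R/2)}\lesssim R^{-M}|\theta|^{-M-1/2},\qquad\|r_\zeta\|\lesssim R^{-M-1}|\theta|^{-M-1/2}.$$
Using $(A-\zeta)\eta v_\zeta=\eta k_0+r_\zeta$ for both $\zeta$ and $\bar\zeta$,
$$\langle\eta k_0,(A-\zeta)^{-1}\eta k_0\rangle=\langle\eta^2k_0,v_\zeta\rangle-\langle\eta v_{\bar\zeta},r_\zeta\rangle+\langle r_{\bar\zeta},(A-\zeta)^{-1}r_\zeta\rangle.$$
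The left side and the first term on the right equal $\tau(\zeta)$ and $\tau_0(\zeta)$, up to $O(R^{-M}|\theta|^{-1})$. The other two terms are $O((R|\theta|)^{-2M-1})$ and $O((R|\theta|)^{-2M-2})$. This proves the first line of (10).

The density of $\mu_0$ is smooth near $1$, so $\tau_0$ is bounded on the circle. Hence $|\tau(\zeta_1)|\lesssim1$ for $\zeta_1=e^{i/R}$. For $|\theta|\le1/R$ and $\lambda\ge0$ we have $|\lambda-\zeta|\gtrsim R|\theta||\lambda-\zeta_1|$. Therefore
$$|\tau(\zeta)-\tau(\zeta_1)|\lesssim\frac1{R^2|\theta|}\int\frac{d\mu}{|\lambda-\zeta_1|^2}\lesssim\frac{\operatorname{Im}\tau(\zeta_1)}{R|\theta|},$$
which proves the second line. ∎

**Lemma 6.** Let $A_n$ and $A$ be such extensions on $U_n$ and $U$. Suppose that each compact subset of $U$ lies in $U_n$ for large $n$, and that
$$\langle f,(A_n+t)^{-1}f\rangle\to\langle f,(A+t)^{-1}f\rangle\qquad(f\in C_c^\infty(U),\ t>0).$$
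Then $e_{A_n}\to e_A$ pointwise on $U$.

*Proof.* The spectral measures at $f$ converge vaguely, so $\|(1-A_n)_+^{\gamma/2}f\|\to\|(1-A)_+^{\gamma/2}f\|$. Take for $f$ a mollifier of radius $\varepsilon$ at $x$. By (9), these norms differ from $e_{A_n}(x)^{1/2}$ and $e_A(x)^{1/2}$ by $O(\varepsilon)$, uniformly for large $n$. ∎

For any of the operators in Theorems 3 and 4, with eigenpairs $(\Lambda_j,u_j)$, put
$$F_h=h^d\sum_j(1-h^{2m}\Lambda_j)_+^\gamma u_j^2-L_{\gamma,d}\quad\text{in }\Omega,\qquad F_h=0\quad\text{outside }\Omega.$$
The second coefficient in the expansion of $R_\gamma$ is $\lim_{h\to0}h^{-1}\int F_h$. From now on constants may depend on $\Omega$.

**Lemma 7.** Suppose $|\omega_t|\lesssim t$ for all $t>0$, and let $r=1+2m/d$. For $h\le1\le T$,
$$h^{-1}\int_{\Omega\setminus\omega_{Th}}|F_h|\lesssim T^{-\gamma},\qquad h^{-1}\int|F_h|^r\lesssim1.$$

*Proof.* By Lemma 5, $|F_h|\lesssim(h/\delta)^{1+\gamma}$ on $\Omega\setminus\omega_h$. Summing over dyadic layers gives the first bound, and the second outside $\omega_h$.

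Now rescale so that $h=1$, and let $\rho=\sum_{\Lambda_j\le1}u_j^2$. It remains to show that $\int_{\omega_1}\rho^r\lesssim|\omega_3|$.

Let $\eta$ be a mollification of $1_{\{\delta<2\}}$ at scale $1/2$. Its derivatives are supported in $X=\{3/2\le\delta\le5/2\}$. Since $\eta=1$ near $\partial\Omega$, the functions $\eta u_j$ and $\eta^2u_j$ lie in the form domain. For $\Lambda_j\le1$, Leibniz's rule and interior regularity give
$$Q(\eta u_j)=Q(u_j,\eta^2u_j)+O(\|u_j\|^2_{H^m(X)})\lesssim\|u_j\|^2_{L^2(\omega_3)},$$
and likewise for $Q_a$.

Let $\psi_j$ be the extension of $\eta u_j$ to $\mathbb R^d$: by zero in the Dirichlet case, and by Stein's operator otherwise. Stein's operator is bounded on $L^2$ and on $H^2$, uniformly under our rescalings. Thus
$$\Big\|\sum c_j\psi_j\Big\|^2\lesssim\sum|c_j|^2,\qquad\sum\|D^m\psi_j\|^2\lesssim\int_{\omega_3}\rho.$$

We use Rumin's argument [Ru]. Split $\psi_j=\psi_j^{\le s}+\psi_j^{>s}$ at the frequency $|\xi|^{2m}=s$. The first bound implies $\sum|\psi_j^{\le s}(x)|^2\lesssim s^{d/(2m)}$. So
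$$\sum\|D^m\psi_j\|^2=\int\!\!\int_0^\infty\sum|\psi_j^{>s}|^2ds\,dx\ge\int_{\omega_1}\int_0^\infty\big(\sqrt\rho-Cs^{\frac d{4m}}\big)_+^2ds\,dx\gtrsim\int_{\omega_1}\rho^r.$$
By (9), $\rho\lesssim1$ outside $\omega_1$. Hence $\int_{\omega_1}\rho^r\lesssim\int_{\omega_1}\rho+|\omega_3|<\infty$, and Young's inequality finishes the proof. ∎

## 4. Boundary layers

We blow up at almost every boundary point. Comparison with half-spaces at most boundary points also underlies [Br, FL1]. For the measure theory used, see [EG].

Assume $S(\Omega)<\infty$. The supremum defining $S$ is attained, by taking a countable union. Up to an $\mathcal H^{d-1}$-null set, we may split the reduced boundary $\partial^*\Omega$ and a maximizing set into countably many disjoint compact *sheets* $K_i$. Each sheet lies in a Lipschitz graph $x_d=\varphi(x')$ in suitable coordinates. Let $K_i'$ be its projection to $\mathbb R^{d-1}$.

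Let $\Sigma=\bigcup K_i$, and let $\sigma$ be the measure $\mathcal H^{d-1}$ on $\Sigma$, doubled on $Z$. Then $\sigma(\Sigma)=S(\Omega)$.

Put $\Omega_{y,h}=(\Omega-y)/h$. Almost every $y\in K_i$ has the following properties:

- $y'$ is a density point of $K_i'$, and the graph is differentiable there, with unit normal $\nu$. Consequently $\operatorname{dist}(y+hw,K_i)/h\to|\nu\cdot w|$.
- $\Omega_{y,h}\to U_y$ locally in measure, where $U_y=\{\nu\cdot w>0\}$ if $y\in\partial^*\Omega$, and $U_y=\{\nu\cdot w\ne0\}$ if $y\in Z$.

We only consider such $y$. Below, $h\to0$ along a sequence, $K=K_1\cup\dots\cup K_n$, and $K^t$ is the open $t$-neighbourhood of $K$.

Let $G_h$ be functions vanishing outside $\Omega$. We say they have *profile* $g$ if, for a.e. $y\in\Sigma$,
$$G_h(y+hw)-g(|\nu\cdot w|)\to0\quad\text{locally in measure on }U_y.$$
They have *lower profile* $g$ if this holds for the negative part of the difference.

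**Lemma 8.** (a) If $G_h$ has profile $g$ and $h^{-1}\int|G_h|^r\lesssim1$ for some $r>1$, then $g\in L^1(0,T)$ for every $T>0$, and
$$h^{-1}\int_{K^{Th}}G_h\to\sigma(K)\int_0^Tg.$$

(b) If $G_h\ge0$ has a bounded integrable lower profile $g\ge0$, then
$$\liminf h^{-1}\int_{K^{Th}}G_h\ge\sigma(K)\int_0^Tg.$$
If in addition $h^{-1}\int G_h\to S(\Omega)\int_0^\infty g$, then a subsequence has profile $g$.

*Proof.* The sets $K_i^{Th}$, $i\le n$, are disjoint for small $h$, so we work on one sheet. For $I=[-J,J]^{d-1}$ and $y=(y',\varphi(y'))$, Fubini's theorem gives
$$h^{-1}\int_{K_i^{Th}}G_h=\frac1{|I|}\int_{\mathbb R^{d-1}}\int_{I\times\mathbb R}(G_h1_{K_i^{Th}})(y+hw)\,dw\,dy'.$$
The integrand is supported in a fixed bounded set. For each $y'\notin K_i'$ it vanishes for small $h$. Compare it with
$$\tilde g=1_{K_i'}(y')\,1_{U_y}(w)\,1_{\{|\nu\cdot w|<T\}}\,g(|\nu\cdot w|).$$
Since $d\mathcal H^{d-1}=dy'/|\nu_d|$, we have $|I|^{-1}\iint\tilde g=\sigma(K_i)\int_0^Tg$.

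In (a), the integrand converges to $\tilde g$ in measure. It is bounded in $L^r$, by the same identity applied to $|G_h|^r$. So it converges in $L^1$.

In (b), the negative part of its difference from $\tilde g$ tends to zero in $L^1$. This gives the inequality. It also shows that the $L^1$ distance to $\tilde g$, divided by $|I|$, equals
$$h^{-1}\int_{K_i^{Th}}G_h-\sigma(K_i)\int_0^Tg+o(1).$$
Under the additional assumption, the sum of these distances over $i\le n$ has upper limit at most $S(\Omega)\int_0^\infty g-\sigma(K)\int_0^Tg$. This tends to zero as $n,T\to\infty$.

For $y\in K_i$ and $|w|<J<T$, the cutoffs involving $T$ equal one. Hence $G_h(y+hw)\to1_{U_y}(w)g(|\nu\cdot w|)$ in $L^1(K_i'\times B(0,J))$, for every $i$ and $J$. A diagonal subsequence has profile $g$. ∎

Since $\Sigma\subset\partial\Omega$, the functions $1_{\omega_h}$ have lower profile $1_{(0,1)}$. So
$$\liminf_{h\to0}|\Omega\cap K^h|/h\ge\sigma(K),\qquad\liminf_{h\to0}|\omega_h|/h\ge S(\Omega).\tag{11}$$
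This argument uses only finitely many sheets at a time, so it applies whenever $\operatorname{Per}(\Omega)<\infty$.

**Lemma 9.** Let $y\in K_i$, $\varphi_h(w')=(\varphi(y'+hw')-\varphi(y'))/h$ and $\ell(w')=\nabla\varphi(y')\cdot w'$.

(a) If $v_h\rightharpoonup v$ in $H^1(\mathbb R^d)$, then the traces $v_h(\cdot,\varphi_h)$ converge to $v(\cdot,\ell)$ in $L^2_{\rm loc}(\mathbb R^{d-1})$.

(b) If $v_h\in H^m_0(\Omega_{y,h})$ and $v_h\rightharpoonup v$ in $H^m(\mathbb R^d)$, then $v|_U\in H^m_0(U)$ for each component $U$ of $U_y$.

*Proof.* On any ball,
$$\|v_h(\cdot,\varphi_h)-v_h(\cdot,\ell)\|^2\le\|\varphi_h-\ell\|_\infty\|\partial_dv_h\|^2\to0.$$
The trace on a fixed hyperplane is locally compact, so (a) follows.

In (b), the traces of $\partial^\alpha v_h$, $|\alpha|<m$, vanish a.e. on $(K_i'-y')/h$. These sets converge locally in measure to $\mathbb R^{d-1}$. By (a), the traces of $\partial^\alpha v$ on $\nu^\perp$ vanish. ∎

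## 5. Proof of Theorem 3

Call $y$ *regular* along a sequence $h\to0$ if each compact subset of $U_y$ lies in $\Omega_{y,h}$ for small $h$. It suffices to prove each limit along a subsequence of an arbitrary sequence.

### Part (i)

By (M) and Lemma 8(b), we may assume that $1_{\omega_h}$ has profile $1_{(0,1)}$. We claim that a.e. $y$ is then regular.

If $y$ is not regular, there are points $w_h\notin\Omega_{y,h}$ converging along a subsequence to some $w_0\in U_y$. Along it, $1_{\omega_h}(y+h\,\cdot)\to1$ in measure on $U_y\cap B(w_0,1)$. This set has a nonempty open part on which $|\nu\cdot w|>1$, contradicting the profile.

Let $y$ be regular and let $U$ be a component of $U_y$. Let $A_h$ and $A$ be the Dirichlet operators on $\Omega_{y,h}$ and $U$. For $\psi\in C_c^\infty(U)$ and $t>0$, the functions $(A_h+t)^{-1}\psi$ are bounded in $H^m(\mathbb R^d)$. Each weak limit restricts to an element of $H^m_0(U)$, by Lemma 9. It solves $((-\Delta)^m+t)v=\psi$ in $U$, because $y$ is regular. So it equals $(A+t)^{-1}\psi$ on $U$.

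By Lemma 6, $F_h$ has profile $f(t)=e_A(w)-L_{\gamma,d}$, where $t=|\nu\cdot w|$. By Euclidean invariance, $f$ depends only on $d,m,\gamma$. By Lemmas 5, 7 and 8(a), $f\in L^1(0,\infty)$.

Lemma 7 and Hölder's inequality give
$$\Big|h^{-1}\int F_h-h^{-1}\int_{K^{Th}}F_h\Big|\lesssim T^{-\gamma}+\big(|\omega_{Th}\setminus K^{Th}|/h\big)^{1-1/r}.\tag{12}$$
By (M) and (11),
$$\limsup|\omega_{Th}\setminus K^{Th}|/h\le T\big(S(\Omega)-\sigma(K)\big).$$
Apply Lemma 8(a), then let $n\to\infty$, and finally let $T\to\infty$. We obtain
$$h^{-1}\int F_h\to S(\Omega)\int_0^\infty f.\tag{13}$$

This is (3), with $\kappa$ independent of $\Omega$. The constant is independent of $\gamma$ because higher Riesz means are fractional integrals of lower ones. For $m\le2$, comparison with (2) on a ball identifies it.

For the eigenvalue averages, use $\sum_{j\le k}\Lambda_j=\max_z(kz-R_1(z))$ and (3) with $\gamma=1$. Evaluating at $z_k$ gives the lower bound. For the upper bound, note that the maximum is attained at $\Lambda_k\sim z_k$, while $kz-L_{1,d}|\Omega|z^{1+d/4}$ is largest at $z_k$. So the second term of the sum is $\frac14\kappa_dL_{1,d-1}S(\Omega)z_k^{(d+3)/4}$. Dividing by $k$ gives $M_d^*$.

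### Part (ii)

Assume $d<2m$ and (13). For open $U$, the diagonal of the Dirichlet Green function of $(-\Delta)^m+1$ is
$$\mathcal G_U(x)=\sup\{|v(x)|^2:v\in H^m_0(U),\ Q(v)+\|v\|^2\le1\}.$$
It is at most the constant $\mathcal G_*=\mathcal G_{\mathbb R^d}$. Since $H^m(\mathbb R^d)\subset C^{0,1/2}$, it is continuous and satisfies $\mathcal G_U(x)\le C\operatorname{dist}(x,U^c)$. Put
$$G_h(x)=1_\Omega(x)\big(\mathcal G_*-\mathcal G_{\Omega/h}(x/h)\big)\ge0,\qquad g(t)=\mathcal G_*-\mathcal G_{\{x_d>0\}}(0,t).$$
Then $0\le g(t)<\mathcal G_*$ for $t>0$.

The formula $(1+\lambda)^{-1}=(\gamma+1)\int_0^\infty(s-\lambda)_+^\gamma(1+s)^{-\gamma-2}ds$ gives
$$G_h=-\int_0^\infty F_{hs^{-1/(2m)}}\,d\mu(s),\qquad g(t)=-\int_0^\infty f(ts^{1/(2m)})\,d\mu(s),$$
where $d\mu=(\gamma+1)s^{\gamma+d/(2m)}(1+s)^{-\gamma-2}ds$. Both $\mu$ and $s^{-1/(2m)}\mu$ are finite measures.

The bound $\mathcal G_U\le\mathcal G_*$ shows that the $F_h$ are uniformly bounded. Together with (13), this gives $\sup_{h>0}h^{-1}|\int F_h|<\infty$. By dominated convergence,
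$$h^{-1}\int G_h\to S(\Omega)\int_0^\infty g.$$

Weak compactness and Lemma 9(b) give $\limsup\mathcal G_{\Omega_{y,h}}(w)\le\mathcal G_U(w)$ on each component $U$ of $U_y$. So $g$ is a lower profile of $G_h$. By Lemma 8(b), it is a profile along a subsequence.

If points outside $\Omega_{y,h}$ accumulated at some $w_0\in U_y$, we would get $g(|\nu\cdot w|)\ge\mathcal G_*-C|w-w_0|$ near $w_0$. This is impossible, since $g$ is continuous and $g<\mathcal G_*$. Hence a.e. $y$ is regular. It follows that $\delta(y+hw)/h\to|\nu\cdot w|$ on $U_y$, so $1_{\omega_{\varepsilon h}}$ has profile $1_{(0,\varepsilon)}$.

Fix $\varepsilon\le1$ so small that $G_h\ge\mathcal G_*/2$ on $\omega_{\varepsilon h}$. Split $\omega_{\varepsilon h}$ into its parts inside and outside $K^{Th}$. Lemma 8 gives
$$\limsup\frac{|\omega_{\varepsilon h}|}h\le\varepsilon\sigma(K)+\frac2{\mathcal G_*}\Big(S(\Omega)\int_0^\infty g-\sigma(K)\int_0^Tg\Big).$$
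Letting $n,T\to\infty$ and using (11) proves (M). ∎

## 6. Proof of Theorem 4

Here (M) holds. We choose the sheets in local boundary graphs, each lying either in $\Gamma_V$ or in its complement. At a.e. $y$, the rescaled boundary converges locally uniformly to the boundary of the half-space $U=U_y$.

Let $V_h$ be the rescaled form domain on $\Omega_{y,h}$. Define a model space $V_y$ as follows. For the free plate, $V_y=H^2(U)$. Otherwise, $V_y$ is the Navier or Kuttler–Sigillito space of $U$ if $y\in\Gamma_V$, and $V_y=H^2_0(U)$ if $y\notin\Gamma_V$.

We verify the two conditions of Mosco convergence for a.e. $y$.

**(A)** If $v_h\rightharpoonup v$ in $H^2(\mathbb R^d)$ and $v_h|_{\Omega_{y,h}}\in V_h$, then $v|_U\in V_y$.

**(B)** For each $\psi$ in a set with dense span in $V_y$, there are $\psi_h\in V_h$ with $1_{\Omega_{y,h}}\partial^\alpha\psi_h\to1_U\partial^\alpha\psi$ in $L^2$ for all $|\alpha|\le2$.

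These conditions imply the expansions. The Stein extensions of solutions of the resolvent equation are bounded in $H^2(\mathbb R^d)$. By (A) their weak limits lie in $V_y$, and by (B) we can pass to the limit in the weak equation. Lemma 6 then gives, on each sheet, the profile $f_y$ of the model operator. Lemma 8(a), applied sheet by sheet, and (12) give
$$h^{-1}\int F_h\to\int_{\partial\Omega}\int_0^\infty f_y(t)\,dt\,d\mathcal H^{d-1}(y).$$
On a ball $\Gamma_V$ has full measure, so (2) identifies each model integral.

**Proof of (A).** There is nothing to prove for the free plate. Otherwise, let $y$ be a Lebesgue point of the orthogonal projection onto $W(\cdot)$. Lemma 9(a) shows that $\nabla v\in W(y)$ on $\partial U$, and also that $v=0$ there in the Navier case. This settles the Navier case, and the Kuttler–Sigillito case when $y\in\Gamma_V$.

In the remaining case $\partial_\nu v=0$ on $\partial U$, and the trace of $v$ is constant in some tangential direction. Being in $L^2$, the trace vanishes. So $v\in H^2_0(U)$.

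**Proof of (B).** For $\psi\in C_c^\infty(U)$ take $\psi_h=\psi$. For the free plate do the same with $\psi\in C_c^\infty(\mathbb R^d)$. It remains to treat $y\in\Gamma_V$.

Extend the functions $v_i$ defining $W$ to $H^2(\mathbb R^d)$. For a.e. $y\in\partial\Omega$, the averages of $\nabla v_i$ over $B(y,h)$ converge to the trace $\nabla v_i(y)$, and $h^{1-d}\int_{B(y,h)}|D^2v_i|^2\to0$ [EG]. By Poincaré's inequality, for each finite linear combination $v$ of the $v_i$ there are constants $c_h$ such that
$$\frac{v(y+hw)-c_h}h\to\nabla v(y)\cdot w\quad\text{in }H^2_{\rm loc}(\mathbb R^d).\tag{14}$$

*Navier.* Choose $v$ with $\nabla v(y)=\nu$. Since $v=0$ on $\partial\Omega$, taking traces in (14) shows that $c_h/h\to0$. By odd reflection and mollification, the functions $\psi=(\nu\cdot w)\eta(w)$ with $\eta\in C_c^\infty(\mathbb R^d)$ are dense in $V_y$. Take $\psi_h=h^{-1}v(y+hw)\eta(w)$.

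*Kuttler–Sigillito.* Let $w^\parallel$ denote coordinates on $\nu^\perp$. Fix $\vartheta\in C_c^\infty(\mathbb R)$ equal to $1$ near $0$. By even reflection and mollification, $C_c^\infty(U)$ and the functions $\Phi(w^\parallel)\vartheta(\nu\cdot w)$, $\Phi\in C_c^\infty(\mathbb R^{d-1})$, together have dense span in $V_y$.

Since $W(y)=\nu^\perp$, (14) provides maps $X_h\to w^\parallel$ in $H^2_{\rm loc}$ with zero normal derivative on $\partial\Omega_{y,h}$. As $d\le3$, the convergence also holds locally uniformly and in $W^{1,4}_{\rm loc}$.

Put $\psi_h=\Phi(X_h)\vartheta(\nu\cdot w)$ in a large fixed ball, and $\psi_h=0$ outside it. For small $h$, this function vanishes near the boundary of the ball, and $\vartheta=1$ near the part of $\partial\Omega_{y,h}$ inside the ball. So $\psi_h\in V_h$, and the chain rule gives (B).

**The example.** Let
$$\Theta(s)=\sum_{j\ge0}10^{-j}\cos(100^js).$$
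This function is $2\pi$-periodic, has mean zero, and belongs to $C^{0,1/2}$. Let $\Omega$ be bounded by the polar graph with radius $\exp\int_0^s\Theta$ at angle $s$. Its outer normal has angle $s-\arctan\Theta(s)$.

At consecutive extrema of $\cos(100^js)$, the values of $\Theta$ differ by at least $10^{-j}(2-\frac{\pi+2}9)>10^{-j}$. So $\Theta$ oscillates by $\gtrsim\sqrt\varepsilon$ on every interval of length $\varepsilon\le1$. By Hölder continuity, each interval $[s+\varepsilon,s+2\varepsilon]$ then contains an interval of length $\gtrsim\varepsilon$ on which $|\Theta(t)-\Theta(s)|\gtrsim\sqrt\varepsilon$. Summing over dyadic $\varepsilon$ at density points $s$ of a set $P$ gives
$$\iint_{P\times P}\frac{|\Theta(s)-\Theta(t)|^2}{|s-t|^2}\,ds\,dt=\infty\qquad\text{whenever }|P|>0.\tag{15}$$

Suppose $|\Gamma_V|>0$. Then there is a real $v\in V$ whose gradient is a multiple, at least $c>0$, of the unit normal (or unit tangent) on a set $P$ of positive measure. We may take $P$ inside a short interval. For $s,t\in P$,
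$$|\Theta(s)-\Theta(t)|\lesssim|\nabla v(s)-\nabla v(t)|+|s-t|.$$
The trace of $\nabla v$ lies in $H^{1/2}(\partial\Omega)$, which contradicts (15). ∎

## References

[Be] F. A. Berezin, Covariant and contravariant symbols of operators, Izv. Akad. Nauk SSSR Ser. Mat. 36 (1972).

[BPS] D. Buoso, L. Provenzano, J. Stubbe, Semiclassical bounds for spectra of biharmonic operators, arXiv:1904.11877.

[Br] R. M. Brown, The trace of the heat kernel in Lipschitz domains, Trans. Amer. Math. Soc. 339 (1993).

[EG] L. C. Evans, R. F. Gariepy, *Measure Theory and Fine Properties of Functions*, CRC Press, 1992.

[FL1] R. L. Frank, S. Larson, Two-term spectral asymptotics for the Dirichlet Laplacian in a Lipschitz domain, arXiv:1901.09771.

[FL2] R. L. Frank, S. Larson, Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains, Invent. Math. 241 (2025); arXiv:2407.11808.

[FL3] R. L. Frank, S. Larson, Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains, arXiv:2410.04769.

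[FLP] R. L. Frank, S. Larson, P. Pfeiffer, Improved semiclassical eigenvalue estimates for the Laplacian and the Landau Hamiltonian, arXiv:2502.02388.

[GLW] L. Geisinger, A. Laptev, T. Weidl, Geometrical versions of improved Berezin–Li–Yau inequalities, arXiv:1010.2683.

[HPS] E. M. Harrell, L. Provenzano, J. Stubbe, Complementary asymptotically sharp estimates for eigenvalue means of Laplacians, arXiv:1806.10366.

[HS] E. M. Harrell, J. Stubbe, Two-term, asymptotically sharp estimates for eigenvalue means of the Laplacian, J. Spectr. Theory 8 (2018).

[JL] Z. Ji, Y. Luo, Improved lower bounds for Dirichlet eigenvalues of the Laplacian and poly-Laplacian on bounded Euclidean domains, arXiv:2604.20367.

[Kr] P. Kröger, Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space, J. Funct. Anal. 106 (1992).

[La] A. Laptev, Dirichlet and Neumann eigenvalue problems on domains in Euclidean spaces, J. Funct. Anal. 151 (1997).

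[LP] H. A. Levine, M. H. Protter, Unrestricted lower bounds for eigenvalues for classes of elliptic equations and systems of equations with applications to problems in elasticity, Math. Methods Appl. Sci. 7 (1985).

[LY] P. Li, S.-T. Yau, On the Schrödinger equation and the eigenvalue problem, Comm. Math. Phys. 88 (1983).

[Me] A. D. Melas, A lower bound for sums of eigenvalues of the Laplacian, Proc. Amer. Math. Soc. 131 (2003).

[Pl] Å. Pleijel, On a theorem by P. Malliavin, Israel J. Math. 1 (1963).

[Ru] M. Rumin, Balanced distribution-energy inequalities and related entropy bounds, Duke Math. J. 160 (2011).

[SV] Yu. Safarov, D. Vassiliev, *The Asymptotic Distribution of Eigenvalues of Partial Differential Operators*, AMS, 1997.

[Vi] E. Villa, On the outer Minkowski content of sets, Ann. Mat. Pura Appl. 188 (2009).

[We] T. Weidl, Improved Berezin–Li–Yau inequalities with a remainder term, arXiv:0711.4925.

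[WX] Y. Wang, H. Xie, Improved Berezin–Li–Yau bounds for Dirichlet eigenvalues via Fourier coupling and frequency concentration, arXiv:2611.01741.
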